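\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,slashed}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem*{rough}{Theorem 1 (rough version)}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\ts}{t^\star}
\newcommand{\db}{\bar\partial}
\newcommand{\df}{\,d\mathfrak f}
\newcommand{\dd}{\mathsf d}

\title[Boundedness and Morawetz estimates up to extremality]{Boundedness and Morawetz estimates on Kerr--de~Sitter\\ up to and including extremality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove boundedness and Morawetz estimates for the equation $\Box\psi-\mu^2\psi=0$, $0\le\mu^2\le 8\Lambda$, on every subextremal Kerr--de~Sitter black hole and on every extremal one, whose event horizon is degenerate. No symmetry or mode stability is assumed. The constants are uniform in the extremal limit and, after rescaling, in the Nariai limit. The bounded energy carries the weight $r-r_-$ on the transversal derivative, and this weight is optimal.

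This extends a theorem of Mavrogiannis, which concerns subextremal black holes and is conditional on mode stability. We also prove quantitative mode stability on the real axis for $\mu^2\le8\Lambda$. Mode stability was previously known for $\mu^2\le\sqrt2\,\Lambda$, by work of Hintz.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Kerr--de~Sitter metrics are the rotating black hole solutions of $\mathrm{Ric}[g]=\Lambda g$, $\Lambda>0$. With $l^2=3/\Lambda$, they read
\[
g=-\frac{\Delta}{\rho^2}\Big(dt-\frac{a\sin^2\theta}{\Xi}d\varphi\Big)^2+\frac{\rho^2}{\Delta}dr^2+\frac{\rho^2}{\Delta_\theta}d\theta^2+\frac{\Delta_\theta\sin^2\theta}{\rho^2}\Big(a\,dt-\frac{r^2+a^2}{\Xi}d\varphi\Big)^2,
\]
where $\rho^2=r^2+a^2\cos^2\theta$, $\Delta_\theta=1+\frac{a^2}{l^2}\cos^2\theta$, $\Xi=1+\frac{a^2}{l^2}$ and
\[
\Delta=(r^2+a^2)\Big(1-\frac{r^2}{l^2}\Big)-2Mr .
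\]
The \emph{subextremal} set $\mathcal B_l$ consists of the pairs $(a,M)$, $M>0$, for which $\Delta$ has four distinct real roots $\bar r_-<0\le r_-<r_+<\bar r_+$. Its boundary in $\{M>0\}$ consists of the \emph{extremal} (or cold) black holes $r_-=r_+<\bar r_+$, the \emph{Nariai} limits $r_-<r_+=\bar r_+$, and two \emph{ultracold} points $r_-=r_+=\bar r_+$.

Our subject is the Klein--Gordon equation
\begin{equation}\label{KG}
\Box_g\psi-\mu^2\psi=0
\end{equation}
between the event horizon $r=r_+$ and the cosmological horizon $r=\bar r_+$. Mavrogiannis \cite{Ma} proved boundedness and Morawetz estimates for \eqref{KG} at each $(a,M)\in\mathcal B_l$ that satisfies the following condition.
\begin{quote}
(MS): $(a,M)$ can be joined to $\{a=0\}$ by a path in $\mathcal B_l$ along which Carter's radial ode has no real mode solutions.
\end{quote}
For $\mu^2\le8\Lambda$ we remove both (MS) and subextremality.

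\subsection{Previous results}
The theorem of \cite{Ma} builds on \cite{DR} for $a=0$ and on the treatment of subextremal Kerr by Dafermos--Rodnianski--Shlapentokh-Rothman \cite{DRS}. Dyatlov \cite{Dy} proved exponential decay for small $|a|$. Petersen--Vasy \cite{PV} reduced exponential decay on $\mathcal B_l$ to mode stability. After the partial result \cite{CT}, Hintz \cite{Hi} proved mode stability on all of $\mathcal B_l$ for $\mu^2\le\sqrt2\,\Lambda$. Thus the best unconditional result so far is the combination of \cite{Ma} and \cite{Hi}. It covers $\mu^2\le\sqrt2\,\Lambda$ and each fixed subextremal black hole, with no control of the constants at the boundary of $\mathcal B_l$.

For degenerate horizons, Aretakis treated extremal Reissner--Nordstr\"om \cite{Ar1} and axisymmetric waves on extremal Kerr \cite{Ar2}. Gajic studied fixed azimuthal modes on extremal Kerr under an integrability assumption \cite{Ga1}, and charged fields on Reissner--Nordstr\"om \cite{Ga2}. Fang--Giorgi--Wan \cite{FGW} treated extremal Kerr--Newman with $|a|\ll M$. For extremal Reissner--Nordstr\"om--de~Sitter see \cite{RN}. We know of no earlier boundedness or Morawetz estimate for general solutions on extremal Kerr--de~Sitter.

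\subsection{The rough version of Theorem \ref{T1}}
Let $\Sigma_\tau$ be the spacelike slices of Section \ref{S2}, which join the two future horizons. Let $Z$ be the regular radial derivative along them, and put $|\db\psi|^2=|\partial_{\ts}\psi|^2+|\slashed\nabla\psi|^2+\mu^2|\psi|^2$. The non-degenerate energy is
\[
\mathcal E[\psi](\tau)=\int_{\Sigma_\tau}|Z\psi|^2+|\db\psi|^2 .
\]

\begin{rough}
Let $0\le\mu^2\le8\Lambda$, and let $(a,M)$ be subextremal, extremal or Nariai. Every solution of \eqref{KG} satisfies
\[
\sup_{\tau\ge0}\int_{\Sigma_\tau}(r-r_-)|Z\psi|^2+|\db\psi|^2\le C\,\mathcal E[\psi](0),
\]
and a Morawetz estimate, degenerate at trapping, with the same right hand side. The constant $C$ depends only on $l$, $\mu$ and positive lower bounds for $M$ and $\bar r_+-r_-$.
\end{rough}

For a fixed subextremal black hole the weight $r-r_-$ is bounded below, and this is the boundedness statement of \cite{Ma}. Theorem \ref{T3} shows that the weight is optimal. In particular, the best constant in the non-degenerate boundedness estimate is comparable to $(r_+-r_-)^{-1}$.

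\begin{remark}
The bound on $\mu$ is used only for mode stability (Theorem \ref{T2}). Some bound is expected to be necessary, in view of the growing modes of \cite{SR}. We do not claim that $8\Lambda$ is optimal. We also do not prove uniformity as $M\to0$ or at the ultracold points, nor that the right hand side can be replaced by the weighted energy.
\end{remark}

\subsection{Discussion of the proof}
At extremality the red-shift vanishes, and trapped and superradiant frequencies meet at the event horizon. The arguments of \cite{Ma,DRS} therefore degenerate. We prove uniform estimates on $\mathcal B_l$ by a different route and then pass to the limit.

\subsubsection*{Mode stability}
Hintz \cite{Hi} excludes superradiant modes by showing that the two horizons force opposite signs on $\Re(\bar RR')$, where $R$ is the radial function. We use the same mechanism. In place of his multipliers, we show that the potential raised to the power $-1/2$ is convex wherever the potential is positive. This gives the larger range of masses and an explicit lower bound for the Wronskian. Monotonicity results of this kind for $|R|$ go back to Hartman \cite{Ha}.

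\subsubsection*{Near and far parts}
We measure a solution by a positive conserved quantity $\mathcal S$, built from its amplitudes at the horizons. We then split it at a frequency dependent distance from the horizons. The near part sees no trapping, and is estimated with a degenerate red-shift multiplier of the type used by Aretakis \cite{Ar1,Ar2}. For the far part we use the multiplier $\Delta^{-1/2}((r^2+a^2)\partial_t+a\Xi\partial_\varphi)$, whose bulk term vanishes to second order at trapping. This vector field is used near trapping on subextremal Kerr in \cite{PS}; see also \cite{HK}. Here it also supplies the correct weight at the degenerate horizon.

\subsubsection*{Duality}
These estimates bound the energy by $\mathcal S$. The bound of $\mathcal S$ by the data follows from them by a $TT^*$ argument, in the spirit of Kato's smoothing theory \cite{Ka}.

\subsection{Outline}
Sections \ref{S2}--\ref{S5} contain preliminaries, and Section \ref{S6} the detailed statements. Sections \ref{S7} and \ref{S8} deduce Theorem \ref{T1} from two results on the radial ode, which are proved in Sections \ref{S9} and \ref{S10}. Appendix \ref{SA} proves that the weight is optimal.

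\section{The Kerr--de~Sitter spacetime}\label{S2}

\subsection{Parameters and constants}
Let $\overline{\mathcal B}_l$ be the closure of $\mathcal B_l$ in $\{M>0\}$. On it, $\max(M,|a|)\le r_+\le\bar r_+\le l$; see \cite[Lemma 3.2]{Ma}. Put
\[
\kappa=r_+-r_-,\qquad w=\bar r_+-r_+,\qquad \mathcal K=\{(a,M)\in\overline{\mathcal B}_l:\ M\ge\varepsilon_0,\ \kappa+w\ge\varepsilon_0\}.
\]
Here $\varepsilon_0>0$ is arbitrary, and $\mathcal K$ is compact. The constants $c,C$, and those implicit in $\lesssim$, $\sim$ and $O(\cdot)$, depend only on $l,\mu,\varepsilon_0$ and on an exponent $\alpha>0$ introduced below.

\subsection{Regular coordinates}
For $w>0$ write $r=r_++wx$ with $x\in[0,1]$. Primes denote $x$-derivatives. Set
\[
\dd=r-r_-=\kappa+wx,\qquad \Gamma=\frac{\Delta}{w^2}=\frac{r-\bar r_-}{l^2}\,x(1-x)\,\dd .
\]
On $\mathcal K$ we have $\dd\sim x+\kappa$ and $|\Gamma'|\lesssim\dd$. Near $x=0$ and $x=1$ we have $|\Gamma'|\sim\dd$. Define
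\[
W=\frac{(r^2+a^2)\partial_t+a\Xi\partial_\varphi}{w},\qquad \Phi=a\sin\theta\,\partial_t+\frac{\Xi}{\sin\theta}\partial_\varphi,\qquad D=\Gamma\partial_x,
\]
where $\partial_x$ is taken at fixed $t,\theta,\varphi$. Then $\rho^2g^{-1}=\Gamma^{-1}(D^2-W^2)+\Delta_\theta\partial_\theta^2+\Delta_\theta^{-1}\Phi^2$.

Fix a smooth function $\xi_0:[0,1]\to[-1,1]$ equal to $-1$ near $0$ and to $1$ near $1$. Let
\[
\xi=\xi_0\Big(1-\frac{\Delta}{r^2+a^2}\Big)^{1/2}(1+\Gamma)^{-1/2},\qquad \varsigma=\frac{1-\xi^2}{\Gamma}\ \ge\ \max\Big(\frac{w^2}{r^2+a^2},\frac1{1+\Gamma}\Big).
\]
Both functions are smooth on $[0,1]$, uniformly on $\mathcal K$. With $\omega_+=a\Xi/(r_+^2+a^2)$, put
\[
\ts=wt-\int_{1/2}^x\frac{\xi(r^2+a^2)}{\Gamma}dx,\qquad \varphi^\star=\varphi-\omega_+t+\omega_+\int_{1/2}^x\frac{\xi x(r+r_+)}{\Gamma}dx .
\]
Let $Z$ be the $x$-derivative in the coordinates $(\ts,x,\theta,\varphi^\star)$. Then $\partial_{\varphi^\star}=\partial_\varphi$ and
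\[
W=(r^2+a^2)\partial_{\ts}-\omega_+x(r+r_+)\partial_\varphi,\qquad \partial_t=w\partial_{\ts}-\omega_+\partial_\varphi,\qquad D=\Gamma Z-\xi W,
\]
\begin{equation}\label{ginv}
\rho^2g^{-1}=\Gamma Z^2-2\xi ZW-\varsigma W^2+\Delta_\theta\partial_\theta^2+\Delta_\theta^{-1}\Phi^2 .
\end{equation}
Formula \eqref{ginv} defines a Lorentzian metric on $\mathcal M=\mathbb R\times[0,1]\times\mathbb S^2$, which depends continuously in $C^\infty$ on $(a,M)\in\mathcal K$. This includes $w=0$, where it is the rotating Nariai metric \cite{BM}. The slices $\Sigma_\tau=\{\ts=\tau\}$ are spacelike. The future null boundaries of $\mathcal M$ are $\mathcal H^+=\{x=0\}$ and $\bar{\mathcal H}^+=\{x=1\}$.

All integrals use the product of $d\ts$, $dx$ and the round measure on $\mathbb S^2$, and $\slashed\nabla$ is the round gradient. We use the weighted energies
\[
\mathcal E_1[\psi](\tau)=\int_{\Sigma_\tau}\dd|Z\psi|^2+|\db\psi|^2,\qquad \mathcal E_0[\psi](\tau)=\int_{\Sigma_\tau}\Gamma|Z\psi|^2+|\db\psi|^2 .
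\]
For a vector field, a prime differentiates the coefficients. Thus $W'=2r\partial_t$. Finally, we set
\[
X=\Gamma^{1/2}(\Gamma^{-1/2}W)'=2r\partial_t-\frac{\Gamma'}{2\Gamma}W .
\]

\section{Properties of the $\Delta$ polynomial}\label{S3}

\begin{lemma}\label{roots}
Let $\beta=(r_++r_-)/2$ and $\gamma=\bar r_++\beta$. Then
\[
l^2\Delta=(r-r_+)(r-r_-)\big(\gamma^2-(r+\beta)^2\big),\qquad a^2l^2=r_+r_-(\gamma^2-\beta^2),
\]
and moreover $l^2\ge a^2+\gamma^2+2\beta^2$ and $a^2\le\beta^2$.
\end{lemma}

\begin{proof}
The factorisation holds because the roots sum to zero. The constant coefficient gives the second identity. The quadratic coefficient gives $l^2-a^2=\gamma^2+3\beta^2-r_+r_-$. Now use $r_+r_-\le\beta^2$.
\end{proof}

\begin{lemma}\label{convex}
Let $s\ge0$ and $z=1/(r^2-s^2)$. For $0<r\ne s$,
\[
\frac{d^2}{dz^2}(z^2\Delta)=2\Delta(s)-\frac{3M}{2}\int_s^r\Big(1-\frac{s^2}{\varrho^2}\Big)^2d\varrho .
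\]
\end{lemma}

\begin{proof}
With $v=r^2-s^2$, the left side is $2\Delta-2v\Delta_v+v^2\Delta_{vv}$. It tends to $2\Delta(s)$ as $v\to0$, and its $v$-derivative is $v^2\Delta_{vvv}$. Since $\Delta+2Mr$ is quadratic in $v$, we have $\Delta_{vvv}=-\frac34Mr^{-5}$.
\end{proof}

\section{The energy identity and the degenerate red-shift}\label{S4}

Let $\mathcal P=\rho^2(\Box_g-\mu^2)$ and
\[
\mathcal U[\phi]=\Delta_\theta|\partial_\theta\phi|^2+\Delta_\theta^{-1}|\Phi\phi|^2+\mu^2\rho^2|\phi|^2 .
\]
Since $\rho^2\partial_t=wW-a\sin\theta\,\Phi$, we have $|W\phi|^2+\mathcal U[\phi]\sim|\db\phi|^2$.

For $V=k(x)W-f(x)Z$, the divergence identity for the energy current of $V$ reads
\begin{equation}\label{div}
\int_{\mathbb S^2}\partial_{\ts}\mathsf e^V-Z\mathsf j^V+\mathsf k^V=-2\Re\int_{\mathbb S^2}\mathcal P\phi\,\overline{V\phi}.
\end{equation}
The densities are linear in $V$, and are computed from \eqref{ginv}. For $kW$ with $k>0$,
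\begin{align*}
\mathsf e^{kW}&=k(r^2+a^2)\big(\Gamma|Z\phi|^2+\varsigma|W\phi|^2+\mathcal U\big)-\tfrac{2kwa\sin\theta}{\Delta_\theta}\Re(\Phi\phi\,\overline{W\phi})\ \sim\ k\big(\Gamma|Z\phi|^2+|\db\phi|^2\big),\\
\mathsf j^{kW}&=2k\Re(D\phi\,\overline{W\phi}),\qquad \mathsf k^{kW}=2\Re\big(D\phi\,\overline{(kW)'\phi}\big).
\end{align*}
For $-fZ$, writing $A=|W\phi|+|\partial_t\phi|$,
\begin{align*}
\mathsf e^{-fZ}&=-2f\xi(r^2+a^2)|Z\phi|^2+O(|f||Z\phi||\db\phi|),\qquad \mathsf j^{-fZ}=f\big(\mathcal U-\Gamma|Z\phi|^2-\varsigma|W\phi|^2\big),\\
\mathsf k^{-fZ}&=(f\Gamma'-f'\Gamma)|Z\phi|^2+f'\big(\mathcal U-\varsigma|W\phi|^2\big)+O\big(|f|(A|Z\phi|+A^2+\mu^2|\phi|^2)\big).
\end{align*}
Define
\[
\|\phi\|_*^2=\int_{\mathcal M}|D\phi|^2+|W\phi|^2+|\partial_t\phi|^2+\dd\,\mathcal U[\phi]+|\mathcal P\phi|^2 .
\]

\begin{proposition}\label{red}
Let $\phi$ be smooth in the interior of $\mathcal M$, and smooth up to the horizons in $\{\ts\ge1\}$. Then, with all integrals on the left restricted to $\ts\ge1$,
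\begin{equation}\label{red1}
\sup_{\tau\ge1}\mathcal E_1[\phi](\tau)+\int_{\mathcal H^+\cup\bar{\mathcal H}^+}\big(|W\phi|^2+\dd|\db\phi|^2\big)+\int_{\mathcal M}\big(\dd^2|Z\phi|^2+|\db\phi|^2\big)\lesssim\mathcal E_1[\phi](1)+\|\phi\|_*^2 .
\end{equation}
If $\phi$ is axisymmetric and $\mathcal P\phi$ is supported where $\dd\gtrsim1$, then also
\begin{equation}\label{red2}
\sup_{\tau\ge1}\int_{\Sigma_\tau}\dd^{1/2}|Z\phi|^2\lesssim\mathcal E[\phi](1)+\|\phi\|_*^2 .
\end{equation}
\end{proposition}

\begin{proof}
Take $V=C_*W-fZ$ with $f=-\xi\dd$ and $C_*$ large. Since $1-\xi^2=\varsigma\Gamma$, we have $\mathsf e^V\sim\dd|Z\phi|^2+|\db\phi|^2$. The flux through either horizon is
\[
-\xi\,\mathsf j^V=2C_*|W\phi|^2+\dd\big(\mathcal U-\varsigma|W\phi|^2\big)\gtrsim|W\phi|^2+\dd|\db\phi|^2 .
\]
The function $\Gamma/\dd$ has uniformly simple zeros at $x=0,1$, and $w\ge\varepsilon_0-\kappa$. Hence
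\[
f\Gamma'-f'\Gamma=-\xi\dd^2(\Gamma/\dd)'+\xi'\dd\,\Gamma\ge c\,\dd^2-C\Gamma^2,\qquad f'\ge c-C\dd .
\]
As $\Gamma|Z\phi|\le|D\phi|+|W\phi|$, it follows that
\[
\mathsf k^V\ge c\big(\dd^2|Z\phi|^2+|\db\phi|^2\big)-C\big(|D\phi|^2+A^2+\dd\,\mathcal U\big).
\]
Also $|V\phi|\lesssim|W\phi|+\dd|Z\phi|$. Integrating \eqref{div} gives \eqref{red1}.

For \eqref{red2} take $V=C_*(1+\dd^{1/2})W-fZ$ with $f=-\xi\dd^{1/2}$. As before, $\mathsf e^V\sim\dd^{1/2}|Z\phi|^2+|\db\phi|^2$ and the horizon fluxes are non-negative. Where $\dd\gtrsim1$, all spacetime terms are controlled by \eqref{red1}. Where $\dd$ is small, we have $\mathcal P\phi=0$, $w\sim1$, $f'\sim\dd^{-1/2}$ and $f\Gamma'-f'\Gamma\gtrsim\dd^{3/2}$. Axisymmetry gives $A\lesssim|W\phi|$. In that region, therefore,
\[
\mathsf k^{-fZ}\ge-C\dd^{-1/2}|W\phi|^2-C|\db\phi|^2,\qquad \mathsf k^{(1+\dd^{1/2})W}\ge c\,\dd^{-1/2}|W\phi|^2-C\big(\dd^2|Z\phi|^2+|\db\phi|^2\big).
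\]
For large $C_*$ the negative part of $\mathsf k^V$ is again controlled by \eqref{red1}.
\end{proof}

\section{Carter's separation of variables}\label{S5}

In this section the parameters are subextremal.

\subsection{The radial ode}
For $\omega\in\mathbb R$ and $m\in\mathbb Z$, let $\lambda=\lambda_{m\ell}(\omega)\ge0$, $\ell\ge|m|$, be the eigenvalues in increasing order of
\[
-\frac1{\sin\theta}\partial_\theta(\Delta_\theta\sin\theta\,\partial_\theta)+\frac1{\Delta_\theta}\Big(\frac{\Xi m}{\sin\theta}-a\omega\sin\theta\Big)^2+\mu^2a^2\cos^2\theta .
\]
The eigenfunctions give an orthonormal basis $Y_{m\ell}=S_{m\ell}(\theta;\omega)e^{im\varphi}$ of $L^2(\mathbb S^2)$. The \emph{modes} of a function $\psi$ are the coefficients $R(x;\omega,m,\ell)$ in
\[
\psi=\frac1{\sqrt{2\pi}}\int e^{-i\omega t}\,Y_{m\ell}\,R\df,\qquad \int\df:=\frac1w\int_{\mathbb R}d\omega\sum_{m,\ell}.
\]
With this normalisation Plancherel's identity holds for each fixed $x$. Put
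\[
K=\frac{(r^2+a^2)\omega-a\Xi m}{w},\qquad U=\lambda+\mu^2r^2,\qquad Q=K^2-\Gamma U,\qquad T=K'-\frac{\Gamma'}{2\Gamma}K .
\]
On modes, the operators $W$, $X$ and $\mathcal P$ act as $-iK$, $-iT$ and $\Gamma^{-1}(D^2+Q)$, and $\mathcal U[\psi]$ corresponds to $U|R|^2$. Carter's radial ode is
\begin{equation}\label{ode}
D^2R+QR=0 .
\end{equation}
Since $(K^2/\Gamma)'=2KT/\Gamma$, the symbol $T$ of $X$ vanishes on trapped null geodesics.

For $h\in\{0,1\}$ let $K_h=K|_{x=h}$, and set
\[
\varpi=|K_0|+|K_1|,\qquad L=\varpi+\sqrt{1+\lambda}.
\]
We discard the null set of frequencies with $K_0K_1=0$. The \emph{superradiant} frequencies are those with $K_0K_1<0$.

\begin{lemma}\label{freq}
We have $|K|\le\varpi$ and $\varpi\sim|K_0|+|\omega|\sim|K_0|+|am|$. For every $x\in[0,1]$ we have $|m|+\varpi\lesssim|K(x)|+\sqrt\lambda$.
\end{lemma}

\begin{proof}
The first claims follow from $K=K_0+\omega x(r+r_+)$ and $(r_+^2+a^2)\omega=wK_0+a\Xi m$. The potential of the angular operator gives $\Xi|m|\le|a\omega|+\sqrt{\Xi\lambda}$. Hence $r^2|\omega|\le w|K(x)|+|a|\sqrt{\Xi\lambda}$, and the last claim follows.
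\end{proof}

\subsection{The Wronskian and the horizon amplitudes}
Let $x_*=\int dx/\Gamma$, so that $D=d/dx_*$. By the Frobenius method there are solutions
\[
R_0=|K_0|^{-1/2}e^{-iK_0x_*}(1+O(x)),\qquad R_1=|K_1|^{-1/2}e^{iK_1x_*}(1+O(1-x)),
\]
where the last factors are analytic at $x=0$ and $x=1$ respectively. Their Wronskian is $\mathcal W=R_0DR_1-R_1DR_0$. A real mode solution is a zero of $\mathcal W$.

Any solution of \eqref{ode} can be written as $R=A_hR_h+B_h\overline{R_h}$, for $h=0$ and for $h=1$. Define
\[
N=N(R)=\sum_{h=0,1}|A_h|^2+|B_h|^2 .
\]
The function $E=|DR|^2+Q|R|^2$ satisfies
\begin{equation}\label{E}
E'=Q'|R|^2,\qquad E(h)=2|K_h|\big(|A_h|^2+|B_h|^2\big)\le2|K_h|N .
\end{equation}

\subsection{Sufficiently integrable solutions}
We call a smooth solution $\psi$ on $\{0<x<1\}$ \emph{sufficiently integrable} if $\mu\psi$ and all derivatives of $\psi$ of positive order belong to $L^2(\mathbb R\times I\times\mathbb S^2)$, for each compact $I\subset(0,1)$. Its modes are then defined for almost every $\omega\neq0$, and they solve \eqref{ode}. We set
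\[
\mathcal S[\psi]=\int\varpi N\df .
\]

\section{The detailed version of Theorem \ref{T1}}\label{S6}

Let $\psi_{\ne0}$ be $\psi$ minus its average in $\varphi$.

\begin{maintheorem}[detailed version]\label{T1}
Let $l,\varepsilon_0,\alpha>0$ and $0\le\mu^2\le8\Lambda$. There are $c,C>0$ such that the following holds for all $(a,M)\in\mathcal K$ and all smooth solutions $\psi$ of \eqref{KG} on $\{\ts\ge0\}\subset\mathcal M$. We have the boundedness estimates
\begin{gather}
\sup_{\tau\ge0}\mathcal E_1[\psi](\tau)+\int_{(\mathcal H^+\cup\bar{\mathcal H}^+)\cap\{\ts\ge0\}}|W\psi|^2+\dd|\db\psi|^2\le C\,\mathcal E[\psi](0),\label{M1}\\
\sup_{\tau\ge0}\int_{\Sigma_\tau}|\psi|^2\le C\,\mathcal E[\psi](0)+C\int_{\Sigma_0}|\psi|^2,\label{M2}
\end{gather}
and the Morawetz estimates
\begin{gather}
\int_{\ts\ge0}|D\psi|^2+\Big|\frac{\Gamma}{\dd}X\psi\Big|^2+\dd^\alpha\big(\mu^2|\psi|^2+|\psi_{\ne0}|^2\big)+\zeta\big(\dd^2|Z\psi|^2+|\db\psi|^2\big)\le C\,\mathcal E[\psi](0),\label{M3}\\
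\int_{\ts\ge0}\dd^\alpha\big(\dd^2|Z\psi|^2+|\db\psi|^2\big)\le C\big(\mathcal E[\psi]+\mathcal E[\partial_{\ts}\psi]+\mathcal E[\partial_\varphi\psi]\big)(0).\label{M4}
\end{gather}
Here $\zeta$ is the indicator function of $\{x\le c\kappa\}\cup\{x\ge1-c\}$.
\end{maintheorem}

\begin{maintheorem}[quantitative mode stability]\label{T2}
Let $(a,M)\in\mathcal B_l$ and $0\le\mu^2\le8\Lambda$. If $K_0K_1>0$, then $|\mathcal W|\ge2$. If $K_0K_1<0$, then
\[
|\mathcal W|\ge2\sinh\mathcal I,\qquad \mathcal I=\int_{\{Q<0\}}\sqrt{-Q}\,dx_*>0 .
\]
Moreover $|\mathcal W|\gtrsim1$, uniformly over all frequencies and all $(a,M)\in\mathcal K\cap\mathcal B_l$.
\end{maintheorem}

\begin{maintheorem}[optimality of the weight]\label{T3}
Let $0\le\mu^2\le8\Lambda$. There is $c>0$ with the following property. Let $(a,M)\in\mathcal K$, let $r_*>r_+$ satisfy $\kappa\le r_*-r_+\le c$, and let $I$ be a neighbourhood of $r_*$. Then there are a solution $\psi$ and a time $\tau$ with
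\[
\mathcal E[\psi](0)=1,\qquad \int_{\Sigma_\tau\cap\{r\in I\}}|Z\psi|^2\ge\frac{c}{r_*-r_-}.
\]
In particular, the non-degenerate energy is not uniformly bounded on any extremal black hole.
\end{maintheorem}

\subsection{Logic of the proof}
The set $\mathcal B_l$ is connected \cite[Lemma 2.1]{Ma}. So Theorem \ref{T2} implies (MS) on all of $\mathcal B_l$ for $\mu^2\le8\Lambda$. We may therefore use the following qualitative result.

\begin{theorem}[{\cite[Theorem 9.1]{Ma}}]\label{qual}
Let $(a,M)\in\mathcal B_l$ satisfy (MS), and let $\psi$ be a smooth solution of \eqref{KG} on $\{\ts\ge\tau_0\}\subset\mathcal M$. Then $\mu\psi$ and all derivatives of $\psi$ of positive order are square integrable on $\{\ts\ge\tau_0\}$.
\end{theorem}

The time function of \cite{Ma} differs from $\ts/w$ by a smooth function of $x$, which does not affect this statement. For $\mu^2\le\sqrt2\,\Lambda$ the conclusion also follows from \cite{Hi,PV}. We use Theorem \ref{qual} only to justify Fourier transforms. None of our constants comes from it.

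\section{Estimates for sufficiently integrable solutions}\label{S7}

Throughout this section $(a,M)\in\mathcal K\cap\mathcal B_l$.

\subsection{The fixed frequency estimate}
Define a weight, independent of $\ell$, by
\[
\vartheta=\min\Big\{1,\ \Big(x+\frac\kappa x\Big)^{1/2}+\Big|\frac{K_0}{am\,x}\Big|^{1/2}\Big\}\quad\text{if }am\ne0,\qquad \vartheta=1\quad\text{if }am=0 .
\]

\begin{theorem}\label{FF}
There are smooth cut-offs $0\le\chi(x;\omega,m,\ell)\le1$, measurable in $\omega$, with the following properties.
\begin{enumerate}
\item[(i)] $\chi\equiv0$ unless $\varpi\sim L$. On the support of $\chi$ we have $c\kappa\le x\le1-c$ and $K^2\lesssim L^2\Gamma$. On the support of $\chi'$ we have $|T|\gtrsim L$. Also $|\partial_x^j\chi|\lesssim_j\kappa^{-j}$.
\item[(ii)] Let $R$ solve \eqref{ode}. Put $R^f=\chi R$, $R^n=(1-\chi)R$ and $H=2\chi'DR+(\Gamma\chi')'R$. Then
\begin{gather}
\int_0^1|DR^n|^2+(\varpi^2+\dd\,U)|R^n|^2+|H|^2\,dx\lesssim\varpi N,\label{FFn}\\
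\int_0^1(\vartheta+\dd^\alpha)\Gamma|(R^f)'|^2+\big(\dd^\alpha+\vartheta^{-1}T^2\big)|R^f|^2\,dx\lesssim\varpi N.\label{FFf}
\end{gather}
\end{enumerate}
\end{theorem}

\begin{proof}
See Section \ref{S10}.
\end{proof}

Let $\psi$ be sufficiently integrable. Its \emph{far part} $\psi^f$ is the function with modes $R^f$, and its \emph{near part} is $\psi^n=\psi-\psi^f$. By (i) and elliptic regularity on $\mathbb S^2$, the function $\psi^f$ and all its derivatives lie in $L^2(\mathcal M)$. Its support is separated from the horizons, and $\Gamma^{1/2}\sim\dd$ there. The modes of $\mathcal P\psi^f=-\mathcal P\psi^n$ are $H$. So \eqref{FFn} gives
\begin{equation}\label{near}
\|\psi^n\|_*^2\lesssim\mathcal S[\psi].
\end{equation}

\subsection{The energy of the far part}

\begin{lemma}\label{hilb}
Fix $x$ and $m$. Multiplication by the indicator function of a half-line in $t$ acts boundedly on Fourier transforms in $L^2(\vartheta\,d\omega)$, with an absolute bound.
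\end{lemma}

\begin{proof}
After conjugation by a phase, this operator is a linear combination of the identity and the Hilbert transform. It is therefore bounded for the weights $1$ and $|\omega-m\omega_+|^{1/2}$, which are $A_2$ weights \cite{HMW}. The class of weights for which a given bound holds is closed under positive linear combinations. It is also closed under reciprocals, because the operator is self-adjoint. Finally, $K_0$ is a multiple of $\omega-m\omega_+$, and $\min(1,v)$ is within a factor $2$ of $(1+v^{-1})^{-1}$.
\end{proof}

\begin{proposition}\label{far}
If $\psi$ is sufficiently integrable, then $\sup_{\tau\in\mathbb R}\mathcal E_1[\psi^f](\tau)\lesssim\mathcal S[\psi]$.
\end{proposition}

\begin{proof}
Write $\phi=\psi^f$, $\mathcal S=\mathcal S[\psi]$ and
\[
\mathcal G=\int_{\Sigma_\tau}\Gamma^{-1/2}\big(\Gamma|Z\phi|^2+|\db\phi|^2\big)\gtrsim\mathcal E_1[\phi](\tau).
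\]
Integrate \eqref{div} over $\{\ts\ge\tau\}$ with $V=\Gamma^{-1/2}W$. This gives
\begin{equation}\label{G}
\mathcal G\lesssim\Big|\int_{\ts\ge\tau}\Gamma^{-1/2}D\phi\,\overline{X\phi}\Big|+\Big|\int_{\ts\ge\tau}\Gamma^{-1/2}\mathcal P\phi\,\overline{W\phi}\Big| .
\end{equation}
For fixed $x$, the region $\ts\ge\tau$ is a half-line in $t$. In the first term we apply Cauchy--Schwarz with the weights $\vartheta^{\pm1}$, and then Lemma \ref{hilb}. By \eqref{FFf}, this term is $\lesssim\mathcal S$.

For the second term write $\mathcal P\phi=X\Psi$, where $\Psi$ has modes $iH/T$. On the support of $H$ we have $1+|K|\Gamma^{-1/2}\lesssim L\lesssim|T|$. Hence
\[
\int_{\mathcal M}|\Psi|^2+\Gamma^{-1}|W\Psi|^2\lesssim\mathcal S,\qquad \int_{\Sigma_\tau}\Gamma^{-1/2}|\Psi|^2\lesssim\int_{\mathcal M}\Gamma^{-1/2}|\Psi||W\Psi|\lesssim\mathcal S .
\]
The second chain comes from integrating $W|\Psi|^2$ over $\{\ts\ge\tau\}$. Next,
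\[
X\Psi\,\overline{W\phi}=W\Psi\,\overline{X\phi}+2ra\Xi\Big(\partial_{\ts}\big(\Psi\,\overline{\partial_\varphi\phi}\big)-\partial_\varphi\big(\Psi\,\overline{\partial_{\ts}\phi}\big)\Big).
\]
Since $\int|X\phi|^2\lesssim\mathcal S$ by \eqref{FFf}, the second term in \eqref{G} is $\lesssim\mathcal S+(\mathcal S\mathcal G)^{1/2}$. As $\mathcal G$ is finite, $\mathcal G\lesssim\mathcal S$.
\end{proof}

\subsection{The bound for $\mathcal S$}
Call a solution \emph{elementary} if $N$ is bounded and its modes are supported on finitely many $(m,\ell)$, and on a compact set of $\omega$ on which $K_0K_1\ne0$. Such solutions are sufficiently integrable.

\begin{lemma}\label{synth}
If $\phi$ is elementary, then $\sup_\tau\mathcal E_0[\phi](\tau)\lesssim\mathcal S[\phi]$.
\end{lemma}

\begin{proof}
The far part is covered by Proposition \ref{far}. For $\phi^n$, integrate \eqref{div} with $V=W$ over $\{\ts\ge\tau,\ \varepsilon\le x\le1-\varepsilon\}$. The spacetime terms are $\lesssim\|\phi^n\|_*^2$, so \eqref{near} applies. For small $\varepsilon$, the flux through either lateral boundary is at most $\int|DR|^2+K^2|R|^2\df$, evaluated at that boundary. As $\varepsilon\to0$, this tends to $\int E(h)\df\le2\mathcal S[\phi]$.
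\end{proof}

\begin{proposition}\label{dual}
Let $\mu^2\le8\Lambda$. Let $F$ be smooth, with compact support in $\{0\le\ts\le1,\ 0<x<1\}$. Let $\psi^{\rm ret}$ and $\psi^{\rm adv}$ be the retarded and advanced solutions of $\mathcal P\phi=F$. Then $\psi=\psi^{\rm ret}-\psi^{\rm adv}$ is sufficiently integrable, and $\mathcal S[\psi]\lesssim\|F\|_{L^2}^2$.
\end{proposition}

\begin{proof}
Theorem \ref{qual} applies to $\psi^{\rm ret}$. It applies to $\psi^{\rm adv}$ through the isometry $(t,\varphi)\mapsto(-t,-\varphi)$. So $\psi$ is sufficiently integrable.

For almost every $\omega$, the modes of $\psi^{\rm ret}$ are $\exp(i\int\xi K\,dx_*)$ times smooth functions on $[0,1]$. They are thus multiples of $R_h$ near $x=h$. If $\hat F$ denotes the modes of $F$, variation of parameters shows that they equal
\[
\mathcal W^{-1}\Big(R_1\int_0^xR_0\hat F\,dx+R_0\int_x^1R_1\hat F\,dx\Big).
\]
For $\psi^{\rm adv}$ one conjugates $R_0$, $R_1$ and $\mathcal W$. Consequently, for the modes of $\psi$,
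\[
N=\sum_{\tilde R}\Big|\int_0^1\hat F\,\overline{\tilde R}\,dx\Big|^2,
\]
where $\tilde R$ runs over $R_0/\mathcal W$, $R_1/\mathcal W$ and their complex conjugates.

If $R_0=A_1R_1+B_1\overline{R_1}$, then $|B_1|=|\mathcal W|/2$. Conservation of $\Im(\overline{R_0}DR_0)$ gives $|A_1|^2\le1+|B_1|^2$. So $N(R_0)\le2+|\mathcal W|^2/2$, and likewise for $R_1$. By Theorem \ref{T2}, $N(\tilde R)\lesssim1$.

Fix one of the four $\tilde R$. Let $b(\omega,m,\ell)$ be bounded, supported as for an elementary solution, with $\int|b|^2\df=1$. Let $\phi_h$ be the elementary solution with modes $i\operatorname{sgn}(K_h)\varpi^{-1/2}b\tilde R$. Then $\mathcal S[\phi_h]\lesssim1$. Let $W_h$ be the Killing field obtained by freezing the coefficients of $W$ at $x=h$. It acts on modes as $-iK_h$, so $W_0\phi_0+W_1\phi_1$ has modes $\varpi^{1/2}b\tilde R$. By Plancherel and Lemma \ref{synth},
\[
\Big|\int\bar b\,\varpi^{1/2}\int_0^1\hat F\,\overline{\tilde R}\,dx\df\Big|=\Big|\int_{0\le\ts\le1}F\,\overline{(W_0\phi_0+W_1\phi_1)}\Big|\lesssim\|F\|_{L^2}.
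\]
Taking the supremum over $b$ proves the claim.
\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S8}

\subsection{Reductions}
It suffices to treat $(a,M)\in\mathcal K\cap\mathcal B_l$. Indeed, each point of $\mathcal K$ is a limit of subextremal points of the corresponding set with $\varepsilon_0/2$ in place of $\varepsilon_0$. For fixed smooth data, the solutions converge smoothly on finite time slabs. Uniform estimates therefore pass to the limit.

The standard energy estimate on $\{0\le\ts\le1\}$ holds uniformly on $\mathcal K$. If $\mu=0$, we subtract from $\psi$ its mean over $\Sigma_0$. This affects only \eqref{M2}, where the last term accounts for it. By Poincar\'e's inequality, we now have $\int_{\Sigma_0}|\psi|^2\lesssim\mathcal E[\psi](0)$ in all cases.

Let $\chi_*(\ts)$ be smooth, equal to $0$ for $\ts\le0$ and to $1$ for $\ts\ge1$. Then $\chi_*\psi$ is the retarded solution with source $F=[\mathcal P,\chi_*]\psi$. We have $\|F\|_{L^2}^2\lesssim\mathcal E[\psi](0)$. Likewise $\sum_h\|W_hF\|_{L^2}^2$ is bounded by the right side of \eqref{M4}. Cutting $F$ off near $x=0,1$ approximates it in these norms.

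So it suffices to prove the estimates in $\{\ts\ge1\}$ for $\psi=\psi^{\rm ret}-\psi^{\rm adv}$ as in Proposition \ref{dual}, with these norms of $F$ on the right. Note that $\psi^{\rm adv}=0$ in this region.

\subsection{Boundedness of the energy}
By Proposition \ref{dual}, Proposition \ref{far} and \eqref{near},
\[
\mathcal S[\psi]+\sup_\tau\mathcal E_1[\psi^f](\tau)+\|\psi^n\|_*^2\lesssim\|F\|_{L^2}^2 .
\]
Hence $\mathcal E_1[\psi^n](1)\lesssim\mathcal E[\psi](1)+\mathcal E_1[\psi^f](1)\lesssim\|F\|_{L^2}^2$. The left side of \eqref{red1} for $\phi=\psi^n$ is therefore $\lesssim\|F\|_{L^2}^2$. Since $\psi=\psi^n$ near the horizons, \eqref{M1} follows.

\subsection{The Morawetz estimates}
The spacetime term in \eqref{red1} controls the contribution of $\psi^n$ to \eqref{M3} and \eqref{M4}. Here we use that $\Gamma X/\dd$ has bounded coefficients.

The contribution of $\psi^f$ to \eqref{M3} is controlled by \eqref{FFf}, because $\zeta\psi^f=0$. On the support of $\chi$ we have $\dd^2\sim\Gamma$ and $K^2/\Gamma+U\lesssim L^2\sim\varpi^2$. By \eqref{FFf} and Proposition \ref{dual}, the contribution of $\psi^f$ to \eqref{M4} is thus at most a constant times
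\[
\int\varpi^3N\df\lesssim\sum_h\mathcal S[W_h\psi]\lesssim\sum_h\|W_hF\|_{L^2}^2 .
\]

\subsection{The zeroth order term}
For $\mu>0$, and for $\psi_{\ne0}$, estimate \eqref{M2} follows from \eqref{M1}. So let $\mu=0$ and let $F$ be axisymmetric. For $m=0$ we have $|K|\sim\varpi$. By Theorem \ref{FF}(i), $\psi^f$ is then supported where $\Gamma\gtrsim1$. Thus \eqref{red2} applies to $\psi^n$, and
\[
\int_{\Sigma_\tau}\dd^{1/2}|Z\psi|^2+|\db\psi|^2\lesssim\|F\|_{L^2}^2 .
\]
Since $\int_0^1\dd^{-1/2}dx\lesssim1$, both $\|Z\psi\|_{L^1(\Sigma_\tau)}$ and $\|\psi-\underline\psi(\tau)\|_{L^2(\Sigma_\tau)}$ are $\lesssim\|F\|_{L^2}$. Here $\underline\psi(\tau)$ is the mean over $\Sigma_\tau$.

Put $k=\xi(r^2+a^2)$. Integrating $\mathcal P\psi=0$ over $\Sigma_\tau$ shows that
\[
\int_{\Sigma_\tau}k'\psi+2kZ\psi-\rho^2g^{-1}(d\ts,d\ts)\,\partial_{\ts}\psi
\]
is constant for $\tau\ge1$. At $\tau=1$ it is $O(\|F\|_{L^2})$. At any later time it equals
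\[
4\pi(r_+^2+\bar r_+^2+2a^2)\,\underline\psi(\tau)+O(\|F\|_{L^2}).
\]
This bounds $\underline\psi(\tau)$ and proves \eqref{M2}.\qed

\section{Mode stability: proof of Theorem \ref{T2}}\label{S9}

Let $j_h=\Re(\overline{R_h}DR_h)$. We have $\Im(\overline{R_0}DR_0)=-\operatorname{sgn}K_0$ and $\Im(\overline{R_1}DR_1)=\operatorname{sgn}K_1$. Hence
\begin{equation}\label{Wr}
|\mathcal W|=|R_0||R_1|\,\Big|\frac{j_1+i\operatorname{sgn}K_1}{|R_1|^2}-\frac{j_0-i\operatorname{sgn}K_0}{|R_0|^2}\Big| .
\end{equation}
If $K_0K_1>0$, the imaginary part gives $|\mathcal W|\ge2$.

From now on $K_0K_1<0$. Then $am\ne0$ and $wK=\omega(r^2-s^2)$ for some $s\in(r_+,\bar r_+)$. In this section dots denote $r$-derivatives, and $\beta,\gamma$ are as in Lemma \ref{roots}.

\subsection{The angular eigenvalue}

\begin{lemma}\label{lam}
We have $\lambda\ge1$ and $\lambda l^2\ge\gamma^2+4\beta^2$.
\end{lemma}

\begin{proof}
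Here $a\omega=\Xi mv$ with $v=a^2/(s^2+a^2)\le\frac12$. Let $S$ be the eigenfunction, as a function of $z=\cos\theta$, normalised in $L^2(dz)$. It vanishes at $z=\pm1$. Completing a square and integrating by parts gives
\[
\lambda\ge\int_{-1}^1\frac{\big|(1-z^2)\Delta_\theta S_z+\Xi|m|zS\big|^2}{(1-z^2)\Delta_\theta}+\Big(\Xi|m|+\Xi^2m^2\,\frac{1-2v+v^2(1-z^2)}{\Delta_\theta}\Big)|S|^2\,dz .
\]
As $\Delta_\theta\le\Xi$ and $s\ge\beta$, we get $\lambda\ge2\Xi(1-v)\ge2\Xi\beta^2/(\beta^2+a^2)$. By Lemma \ref{roots}, $a^2\le\beta^2$ and $\Xi l^2\ge\gamma^2+2(\beta^2+a^2)$. Both claims follow.
\end{proof}

\subsection{Convexity of $Q^{-1/2}$}
Put $k=|\omega||r^2-s^2|$, $G=\Delta/k^2$ and $P=GU$. Then $w^2Q=k^2(1-P)$.

\begin{lemma}\label{mono}
On $(r_+,s)$ the functions $P$ and $rG$ are increasing. On $(s,\bar r_+)$ they are decreasing. On both intervals $G\dot P$ is increasing.
\end{lemma}

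\begin{proof}
On $(r_+,s)$, Lemma \ref{convex} shows that $G$ is a convex function of $1/(s^2-r^2)$. It is positive and vanishes at $r_+$, so it is increasing. Since $1/(s^2-r^2)$ is increasing and convex in $r$, so is $G$. The claims follow, using $G\dot P=G\dot GU+G^2\dot U$.

On $(s,\bar r_+)$, Lemma \ref{roots} shows that $G$ is a positive multiple of $\Pi G_0$, where
\[
G_0=\frac{\gamma^2}{(r+\beta)^2}-1,\qquad \Pi=\Big(1+\frac{s^2-r_+^2}{r^2-s^2}\Big)\Big(1+\frac{s^2-r_-^2}{r^2-s^2}\Big)\Big(1+\frac{\kappa^2/4}{(r+r_+)(r+r_-)}\Big).
\]
The function $\Pi$ is positive, decreasing and convex. By Lemma \ref{lam}, $U$ is a positive multiple of
\[
U_0=\gamma^2+4\beta^2+\nu r^2,\qquad\text{with}\quad 0\le\nu\le\mu^2l^2\le24 .
\]
Let $P_0=G_0U_0$ and $z=r/(r+\beta)\in[\frac12,1)$. Then $\frac{d}{dr}(rG_0)=G_0-2z(G_0+1)<0$. So $rG$ is decreasing.

We claim that $\Theta=\frac{d}{dr}(G_0\dot P_0)$ is non-negative. Writing $v=G_0\ge0$, one computes
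\[
\Theta=2(v+1)(5v+2)\big(v+1+4(1-z)^2+\nu z^2\big)-12\nu zv(v+1)+2\nu v^2 .
\]
This is affine in $\nu$, and positive for $\nu=0$. For $\nu=24$,
\[
\tfrac12\Theta=28(v+1)(5v+2)z^2-8(v+1)(23v+2)z+5v^3+56v^2+37v+10 .
\]
The discriminant of this quadratic in $z$ is $-16(v+1)$ times
\begin{multline*}
7(5v+2)(5v^3+56v^2+37v+10)-4(v+1)(23v+2)^2\\
=124+v\big(168-52(v-1)+(175v+264)(v-1)^2\big).
\end{multline*}
The right side is positive, because $52^2<4\cdot168\cdot264$. This proves the claim.

Thus $-G_0\dot P_0$ is decreasing. It vanishes at $\bar r_+$, so $\dot P_0\le0$, and $P$ is decreasing. Finally, $-G\dot P$ is a positive multiple of
\[
(-\Pi\dot\Pi)\,G_0P_0+\Pi^2(-G_0\dot P_0),
\]
in which every factor is non-negative and decreasing.
\end{proof}

The rational function $P$ vanishes at the horizons and is infinite at $s$. By Lemma \ref{mono}, $\{Q<0\}$ is therefore a single interval $(r_1,r_2)$ containing $s$. Outside $[r_1,r_2]$, the function $f=k^{-1}(1-P)^{-1/2}$ satisfies
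\[
\frac{d}{dr}(\Delta\dot f)=-\frac{\frac{d}{dr}(G\dot k)}{(1-P)^{1/2}}+\frac{k\frac{d}{dr}(G\dot P)}{2(1-P)^{3/2}}+\frac{3kG\dot P^2}{4(1-P)^{5/2}} .
\]
Since $\dot k=2|\omega|r\operatorname{sgn}(r-s)$, all three terms are non-negative by Lemma \ref{mono}. Hence \emph{$Q^{-1/2}$ is a convex function of $x_*$ on each component of $\{Q>0\}$.}

\subsection{The lower bound for the Wronskian}

\begin{lemma}\label{sign}
We have $j_0\ge0$ at $r_1$ and $j_1\le0$ at $r_2$.
\end{lemma}

\begin{proof}
On $(r_+,r_1)$ let $f=Q^{-1/2}$. At $x=0$ we have $Q'=2KK'-\Gamma'U<0$. So $Df$ is asymptotic to a positive multiple of $x$ as $x\to0$. By convexity, $Df>0$ on the whole interval.

Let $R$ be $R_0$ or $\overline{R_0}$, chosen so that $\Im(\bar RDR)=1$. Put
\[
\mathcal J=f|DR-iR/f|^2=f|DR|^2+|R|^2/f-2 .
\]
The ode gives $D(\mathcal J-j_0Df)=-j_0D^2f$. Therefore
\[
D\Big(j_0-\frac{\mathcal J}{Df}\Big)=\frac{D^2f}{(Df)^2}\,\mathcal J\ge0 .
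\]
As $x\to0$, $j_0$ tends to zero and $\mathcal J$ vanishes to second order. Hence $j_0\ge\mathcal J/Df\ge0$ up to $r_1$. For $j_1$, replace $x_*$ by $-x_*$ and use $Q'>0$ at $x=1$.
\end{proof}

On $(r_1,r_2)$ we have
\[
Dj_h=|DR_h|^2+|Q||R_h|^2\ge2|Q|^{1/2}(1+j_h^2)^{1/2}.
\]
Consider the point which divides the integral $\mathcal I$ into two equal parts. By Lemma \ref{sign}, at this point $j_0\ge\sinh\mathcal I$ and $j_1\le-\sinh\mathcal I$. The real part in \eqref{Wr} gives $|\mathcal W|\ge2\sinh\mathcal I$.

It remains to show that $\mathcal I\gtrsim1$ on $\mathcal K$. Let $x_s$ be the zero of $K$. By Lemma \ref{freq} at $x_s$, we have $|\omega|\lesssim\sqrt\lambda$, so $K^2\lesssim\lambda(x-x_s)^2$. Put $b=x_s+\kappa$. Consider the points at distance between $\varepsilon b$ and $2\varepsilon b$ from $x_s$, on the side away from the nearer endpoint of $[0,1]$. There $\varepsilon b^2\lesssim\Gamma\lesssim b^2$. For a small fixed $\varepsilon$, this gives $-Q\ge\lambda\Gamma/2$. Hence $\mathcal I\gtrsim\sqrt\lambda\ge1$.\qed

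\section{Fixed frequency analysis: proof of Theorem \ref{FF}}\label{S10}

By \eqref{E}, $N(R)=N(\Re R)+N(\Im R)$. So we may assume that $R$ is real.

\subsection{The frequency regimes}
Let $\mathcal F_0=\{m=\ell=0\}$ if $\mu=0$, and $\mathcal F_0=\emptyset$ otherwise. On $\mathcal F_0$, testing the angular operator on constants gives $\lambda\le a^2\omega^2$. Thus $Q\sim\varpi^2$ and $|Q'|+U\lesssim\varpi^2$. Gr\"onwall's inequality and \eqref{E} give $E\lesssim\varpi N$ on $[0,1]$. So Theorem \ref{FF} holds on $\mathcal F_0$ with $\chi=0$.

We exclude $\mathcal F_0$ from now on. Then
\begin{equation}\label{nonexc}
\lambda+\mu^2+\varpi^2\gtrsim1 .
\end{equation}
For $m\ne0$ this follows from Lemma \ref{freq}. For $m=0$ and $\ell\ge1$, the min-max principle gives $\lambda\ge2$. We divide the remaining frequencies into
\[
\mathcal F_\flat=\{\varpi<\epsilon_1L\},\qquad \mathcal F_\natural=\{\varpi\ge\epsilon_1L\}.
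\]
The small constant $\epsilon_1$ is fixed in Section \ref{flat}, by conditions which do not involve the constant $\epsilon\ll\epsilon_1$ below.

\subsection{A normal form with a single barrier}
Let
\[
\sigma=r^2-r_-^2\sim\dd,\qquad p=\frac{\Gamma}{\sigma^2}\sim\frac{x(1-x)}{\dd},\qquad y=\int_{1/2}^x\frac{\sigma}{\Gamma}dx,\qquad u=\sigma^{1/2}R .
\]
Then $dx/dy\sim x(1-x)\lesssim e^{-c|y|}$. The logarithms of $\sigma$, $p$ and $dx/dy$ have bounded $y$-derivatives. Also
\begin{equation}\label{dict}
DR=\sigma^{1/2}(u_y-wrpu),\qquad R^2dx=pu^2dy,\qquad \Gamma R'^2dx=(u_y-wrpu)^2dy .
\end{equation}
Put $n=\kappa(r^2-r_+^2)(\bar r_+^2-r^2)/\sigma^2$.

\begin{lemma}\label{normal}
There are frequency independent numbers $c_1\sim1$ and $0\le c_2\lesssim1$, with $c_2=0$ if $\kappa\ge w$, such that
\begin{equation}\label{uode}
u_{yy}+qu=\mathsf ru,\qquad q=\frac{K^2}{\sigma^2}-(\lambda+c_1)p-c_2n,\qquad |\mathsf r|\lesssim x(1-x).
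\end{equation}
The potential $q$ is a convex function of $1/\sigma$. Moreover, $\sigma^2q$ is a polynomial in $x$ of degree at most $4$, and $\sup_{[0,1]}|\sigma^2q|\sim L^2$.
\end{lemma}

\begin{proof}
The ode becomes $u_{yy}+(Q/\sigma^2-S)u=0$, with $S=(wrp)_y+(wrp)^2$. If $\kappa\ge w$, then $\dd\sim1$ and $|S|\lesssim p\lesssim x(1-x)$. In that case we take $c_1=1$ and $c_2=0$.

If $\kappa<w$, then $w\sim1$. Write $p=(1-\kappa/\dd)k$, where $k$ is uniformly smooth and $k(0)\sim1$. Then
\[
S+\mu^2r^2p=r^2(w^2k+\mu^2)\,p+w^2rr_-k\,\frac{\kappa p}{\dd}+O(xp).
\]
Here $\kappa p/\dd$ is $n$ times a uniformly smooth positive function. Freezing the smooth coefficients at $x=0$ gives \eqref{uode}.

As functions of $1/\sigma$, the quotient $K/\sigma$ is affine and $n$ is a concave quadratic. Lemma \ref{convex} with $s=r_-$ shows that $p$ is concave. So $q$ is convex. Finally, the values $K_h^2$ of $\sigma^2q$ at the endpoints control $\varpi^2$. Its value at $x=\frac12$ then controls $\lambda+c_1$.
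\end{proof}

\begin{lemma}\label{well}
Let $u$ be a real solution of $u_{yy}+qu=f$ on an interval $I$.
\begin{enumerate}
\item[(a)] If $q\le0$ on $[y_1,y_2]$, then $|u_y|\le|u_y(y_1)|+|u_y(y_2)|+\|f\|_{L^1}$ on $[y_1,y_2]$.
\item[(b)] Suppose that $q$ is first non-increasing and then non-decreasing, and is positive near both ends of $I$. Suppose that $\|f\|_{L^1}\le B$, and that $\mathsf E=u_y^2+qu^2$ has limits at most $B^2$ at both ends. Then $|u_y|\lesssim B$ on $I$. For each bounded interval $I'\subset I$,
\[
\sup_{I'}|u|\lesssim B|I'|+B\Big(\int_{I'}|q|\Big)^{-1}.
\]
If $q$ is monotone on $[y_1,y_2]$, then $\int_{y_1}^{y_2}|q_y|u^2\lesssim B^2+|\mathsf E(y_1)|+|\mathsf E(y_2)|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By the symmetries $u\mapsto-u$ and $y\mapsto-y$, we may assume that $u\ge0$ and $u_y>0$ at the point considered. To its right, $u_{yy}\ge f$ holds until either $u_y$ vanishes or $y_2$ is reached. Integrating gives the claim.

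(b) We have $\mathsf E_y=q_yu^2+2fu_y$. Move from either end towards the minimum of $q$. As long as $q\ge0$, the quantity $\mathsf E^{1/2}$ increases by at most $\|f\|_{L^1}$. So $|u_y|\le2B$ where $q\ge0$. Part (a) covers the interval on which $q<0$.

Next, $I'$ splits into at most three intervals on which $q$ has a fixed sign. On each of them, $|\int qu|\lesssim B$ by the equation. By the mean value theorem, $|u|\lesssim B/\int_{I'}|q|$ at some point of $I'$. The bound for $u_y$ does the rest. The last claim follows by integrating $\mathsf E_y$.
\end{proof}

\subsection{The near zones}
Let $\kappa_0=\kappa$ and $\kappa_1=1$. At each horizon $h$ we distinguish two cases and define a width $\delta_h$:
\[
\text{(A)}\quad|K_h|\ge\epsilon^2\kappa_hL,\quad \delta_h=\epsilon^3|K_h|/L;\qquad\qquad\text{(B)}\quad|K_h|<\epsilon^2\kappa_hL,\quad\delta_h=\epsilon\kappa_h .
\]
The near zones are $J_h=\{|x-h|\le2\delta_h\}$, and the far zone is $J_*=[\delta_0,1-\delta_1]$.

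\begin{lemma}\label{zones}
The following hold if $\epsilon$ is small enough.
\begin{enumerate}
\item[(a)] In case (A), on $J_h$ we have $\sigma^2q\sim K_h^2$ and $|DR|^2+K_h^2R^2\lesssim|K_h|N$.
\item[(b)] In case (B), on $J_h$ we have $|q_y|\gtrsim L^2p$.
\item[(c)] On $\mathcal F_\natural$ we have $|T|\gtrsim L$ for $\delta_h\le|x-h|\le2\delta_h$.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof the implicit constants do not depend on $\epsilon$. On $J_h$ we have $\Gamma\sim|x-h|(|x-h|+\kappa_h)$ and $|\Gamma'|\sim|x-h|+\kappa_h$. Also $|K'|\lesssim L$.

In case (A), $|K-K_h|\lesssim\epsilon^3|K_h|$ and $L^2\Gamma\lesssim\epsilon K_h^2$ on $J_h$. So $Q\sim\sigma^2q\sim K_h^2$ and $\int_{J_h}|Q'|\lesssim K_h^2$. Gr\"onwall's inequality and \eqref{E} give (a). Moreover $|K\Gamma'/\Gamma|\gtrsim\epsilon^{-3}L$, which gives (c) in this case.

In case (B), on $J_h$ we have $\sigma\sim\kappa_h$, $|K|\lesssim\epsilon\kappa_hL$ and $p\lesssim\epsilon$. Lemma \ref{freq} gives $\lambda+c_1\sim L^2$. Furthermore
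\[
\sigma(K^2/\sigma^2)'=O(\epsilon L^2),\qquad \sigma p'=\Gamma'/\sigma+O(\epsilon),\qquad |\Gamma'|/\sigma\sim1 .
\]
Both $\Gamma'/\Gamma$ and $n'/n$ equal $(x-h)^{-1}+O(\kappa_h^{-1})$. So $n'$ has the same sign as $p'$. Since $q_y=\sigma p\,q'$, we obtain (b).

For $\delta_h\le|x-h|\le2\delta_h$, the same expansion of $\Gamma'/\Gamma$ gives $T=r\omega+O(\epsilon L)$. On $\mathcal F_\natural$ we have $|\omega|\gtrsim\varpi-2|K_h|\gtrsim\epsilon_1L$. This gives (c) when $\epsilon\ll\epsilon_1$.
\end{proof}

We now fix $\epsilon$. In both cases $\delta_h\sim\kappa_h+|K_h|/L$, and $\Gamma\sim\delta_h^2$ for $\delta_h\le|x-h|\le2\delta_h$. Put $\eta=x+\delta_0/x$. On $J_*$,
\begin{equation}\label{farzone}
p\sim1,\qquad \sigma\sim\Gamma^{1/2}\sim x,\qquad |K|\lesssim Lx,\qquad |T|\lesssim L\eta\lesssim L .
\end{equation}
The last bound follows from $\frac{\Gamma'}{2\Gamma}=\frac1x+O(1+\kappa/x^2)$ and $K=K_0+\omega x(r+r_+)$.

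\subsection{The main estimate}

\begin{proposition}\label{main}
For all frequencies outside $\mathcal F_0$ and every $\alpha>0$,
\[
\int_{J_0\cup J_1}\big(|DR|^2+L^2R^2\big)dx+\int_{J_*}\big(\eta^\alpha(\Gamma R'^2+R^2)+\eta^{-1/2}T^2R^2\big)dx\lesssim LN .
\]
\end{proposition}

\begin{proof}
Let $I=(y_0,\infty)$. Here $y_0=y(\delta_0)$ if case (A) holds at $h=0$, and $y_0=-\infty$ otherwise. At a finite end, Lemma \ref{zones}(a) gives $q\sim L^2$ and $\mathsf E\lesssim LN$. At an infinite end, $\mathsf E$ tends to $E(h)/\sigma(h)\lesssim LN$. Therefore Lemma \ref{well}(b) applies to \eqref{uode} with
\[
B=C(LN)^{1/2}+\|\mathsf ru\|_{L^1(I)}<\infty .
\]

\emph{Step 1: pointwise bounds.} We claim that
\begin{equation}\label{pt}
|u_y|\lesssim B,\quad |q|u^2\lesssim B^2+u^2\quad\text{on }I,\qquad\qquad |u|\lesssim B\quad\text{at }x=\tfrac12\text{ and }x=\delta_0 .
\end{equation}
The first bound is part of Lemma \ref{well}. For a polynomial of degree at most $4$, the mean of its modulus over an interval is comparable to its supremum there. Hence the same holds for $q$ on $y$-intervals of length at most $1$. If $|q(y)|\ge1$, apply Lemma \ref{well} on $[y,y+|q(y)|^{-1/2}]$. This gives the second bound.

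At $x=\frac12$ we use $\int_0^1|q|\,dy\gtrsim L^2$, which follows from Lemma \ref{normal}. At $x=\delta_0$, in case (A), we use $q\sim L^2$ and $\mathsf E\le B^2$. In case (B), the interval $\delta_0\le x\le2\delta_0$ has $y$-length $\sim1$, and $|q_y|\gtrsim1$ on it. So $\int|q|\,dy\gtrsim1$ over this interval. This proves \eqref{pt}.

\emph{Step 2: $B^2\lesssim LN$.} Suppose this fails. Then there is a sequence of parameters, frequencies and solutions with $\|\mathsf ru\|_{L^1(I)}=1$ and $LN\to0$. By \eqref{pt}, $|u_y|\lesssim1$ and $|u|\lesssim1+|y|$ on $I$. Along a subsequence the parameters converge in $\mathcal K$, the numbers $c_1,c_2,y_0$ converge, and $u$ converges locally uniformly to some $u_\infty$. Since $|\mathsf r|\lesssim e^{-c|y|}$, we have $u_\infty\not\equiv0$.

If $L\to\infty$, then $\sigma^2q/L^2$ subconverges to a non-zero polynomial. Dividing \eqref{uode} by $L^2$ and passing to the limit in distributions gives $u_\infty\equiv0$. So we may assume that $K_0,K_1,\lambda$ converge. Then $R_\infty=\sigma^{-1/2}u_\infty$ solves the limit of \eqref{ode}.

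If $y_0$ had a finite limit, the Cauchy data of $u$ at $y_0$ would tend to zero, and again $u_\infty\equiv0$. So $y_0\to-\infty$. We now show that, in the limit, $K_h=0$ and $R_\infty DR_\infty\to0$ at both ends.

Suppose first that $\lim\kappa_h>0$. If $h=0$, this forces case (B) far along the sequence. So $|R|\lesssim|\log|x-h||$ near $h$, uniformly. By \eqref{E}, the function $E$ associated with $R_\infty$ tends to $0$ as $x\to h$. For a non-zero solution, this is impossible if $K_h\ne0$. Hence $K_h=0$, and the Frobenius expansion of $R_\infty$ has no logarithm. This gives $R_\infty DR_\infty\to0$.

The remaining possibility is $h=0$ and $\kappa\to0$. Then $\delta_0\to0$, and so $K_0\to0$. As $K_1\to0$ too, the limit has $K\equiv0$. Its potential $q-\mathsf r$ tends to the negative number $-(\lambda+c_1)\lim_{x\to0}p$ as $y\to-\infty$. Since $u_\infty$ grows at most linearly, it decays exponentially together with its derivative. By \eqref{dict}, $R_\infty DR_\infty\to0$.

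Thus $K\equiv0$ in the limit, and integration by parts gives $\int_0^1\Gamma R_\infty'^2+UR_\infty^2\,dx=0$. By \eqref{nonexc}, the limit of $U$ is positive. This contradicts $u_\infty\not\equiv0$.

\emph{Step 3: the near zones.} In case (A) the claim follows from Lemma \ref{zones}(a), since $|J_h|\lesssim|K_h|/L$. In case (B), $q$ is monotone on $J_h$. By \eqref{pt}, $|\mathsf E|\lesssim B^2$ at the inner endpoint of $J_h$. So
\[
\int_{J_h}L^2R^2dx\lesssim\int_{J_h}|q_y|u^2dy\lesssim B^2 .
\]
Also $|DR|^2\lesssim B^2+R^2$ by \eqref{dict}.

\emph{Step 4: the far zone.} By \eqref{pt}, $|u|\lesssim B(1+|\log\eta|)$ on $J_*$. Divide $J_*$ into intervals $I'$ of $y$-length $\sim1$. On each of them $\eta$ is comparable to a constant. Lemma \ref{well} and \eqref{pt} give
\[
\int_{I'}u_y^2+(|q_y|+|q|+1)u^2\,dy\lesssim B^2(1+|\log\eta|)^2 .
\]
Since $\eta$ decays exponentially with the $y$-distance from the ends of $J_*$, summation gives
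\begin{equation}\label{master}
\int_{J_*}\eta^\alpha\big(u_y^2+(|q_y|+|q|+1)u^2\big)dy\lesssim LN .
\end{equation}
By \eqref{dict}, only the term containing $T$ remains.

The function $q/p-K^2/\Gamma+\lambda$ and its $y$-derivative are bounded. Moreover $(K^2/\Gamma)_y=2KT/\sigma$. Together with Lemma \ref{freq}, this gives on $J_*$
\[
\frac{|KT|}{\sigma}\lesssim|q_y|+|q|+1,\qquad L^2\lesssim\frac{K^2}{\sigma^2}+|q|+1 .
\]
Multiply the second inequality by $|T|/L$ and use \eqref{farzone}. The result is $L|T|\lesssim|q_y|+|q|+1$. Hence $T^2\lesssim\eta(|q_y|+|q|+1)$, and \eqref{master} with $\alpha=\frac12$ completes the proof.
\end{proof}

\subsection{The regime $\mathcal F_\natural$}
Let $0\le\chi_0\le1$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Put
\[
\tilde\chi=\chi_0(x/\delta_0)\,\chi_0((1-x)/\delta_1).
\]
Then $\Gamma\tilde\chi'^2+|(\Gamma\tilde\chi')'|\lesssim1$. The support of $\tilde\chi'$ lies in $(J_0\cup J_1)\cap J_*$, where $\eta\sim1$.

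On $\mathcal F_\natural$ we take $\chi=\tilde\chi$. Part (i) of Theorem \ref{FF} follows from \eqref{farzone} and Lemma \ref{zones}(c). Here $L\sim\varpi\sim|K_0|+|am|$, so $\vartheta\sim\eta^{1/2}$ on $J_*$. Also $\dd\lesssim\eta$ on $J_*$, and $|H|^2\lesssim\Gamma R'^2+R^2$. So \eqref{FFn} and \eqref{FFf} follow from Proposition \ref{main}.

\subsection{The regime $\mathcal F_\flat$}\label{flat}
Here we take $\chi=0$. For small $\epsilon_1$, \eqref{nonexc} gives $U\sim L^2$. We first claim that
\begin{equation}\label{ell}
U-K^2/\Gamma+CT^2\ge U/2 .
\end{equation}
This is clear where $K^2\le\Gamma U/2$. Elsewhere $\Gamma\lesssim\epsilon_1^2$, so $x$ is close to a horizon and $\Gamma'^2\gtrsim\Gamma$. There $|K|\Gamma^{-1/2}\gtrsim L$, while $|K'|\lesssim\epsilon_1L$. Thus $T^2\gtrsim K^2/\Gamma$ for small $\epsilon_1$, which proves \eqref{ell}.

Multiplying the ode by $\Gamma^{-1}\tilde\chi^2R$ gives
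\[
\int_0^1\Gamma\big((\tilde\chi R)'\big)^2+(U-K^2/\Gamma)\tilde\chi^2R^2\,dx=\int_0^1\Gamma\tilde\chi'^2R^2\,dx .
\]
With \eqref{ell} and Proposition \ref{main}, we get $L^2\int_0^1R^2dx\lesssim LN$. In particular
\begin{equation}\label{flat1}
\varpi^2\int_0^1R^2dx\lesssim\varpi N .
\end{equation}

Choose $c_0>0$ such that, for $|x-h|\le c_0$, the derivative $(\Gamma U)'$ has the sign of $\Gamma'$ and size $\sim L^2\dd$. By \eqref{E} and \eqref{flat1},
\begin{equation}\label{sonin}
E(x)+cL^2\Big|\int_h^x\dd\,R^2\Big|\le C\varpi N\qquad\text{for }|x-h|\le c_0 .
\end{equation}
For small $\epsilon_1$ we have $-Q\sim L^2$ on $I_0=[c_0/4,1-c_0/4]$. Consider the component of $\{Q<0\}$ which contains $I_0$. At its endpoints, $|DR|^2=E\lesssim\varpi N$ by \eqref{sonin}. Lemma \ref{well}(a), in the variable $x_*$, gives $|DR|^2\lesssim\varpi N$ on $I_0$.

Let $\chi_1$ be a cut-off supported in $I_0$ and equal to $1$ on $[c_0/2,1-c_0/2]$. Multiplying the ode by $\Gamma^{-1}\chi_1^2R$ gives $L^2\int\chi_1^2R^2\lesssim\int\chi_1|R||DR|$. Hence $L^2\int\chi_1^2R^2\lesssim\varpi N$.

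Now average \eqref{sonin} over $c_0/2\le|x-h|\le c_0$ and use $-E\le\Gamma UR^2$. This gives $\int_0^1\dd\,UR^2dx\lesssim\varpi N$. Finally $|DR|^2\le E+\Gamma UR^2$, and $E\le C\varpi N$ on all of $[0,1]$. So $\int_0^1|DR|^2dx\lesssim\varpi N$. Together with \eqref{flat1}, this proves \eqref{FFn} and completes the proof of Theorem \ref{FF}.\qed

\appendix

\section{Null geodesics and the optimality of the weight}\label{SA}

We use Sbierski's characterisation of the energy of Gaussian beams \cite{Sb}. Let $\mathbf n$ be the future unit normal of the slices. Take a compact segment of a future directed null geodesic from $\Sigma_0$ to $\Sigma_\tau$, with momentum covector $\pi$, and any neighbourhood of it. Then there are solutions of the wave equation whose initial $\mathbf n$-energy is $-\pi(\mathbf n)|_{\Sigma_0}$, and whose $\mathbf n$-energy on $\Sigma_\tau$ inside the neighbourhood is arbitrarily close to $-\pi(\mathbf n)|_{\Sigma_\tau}$. The normalised beams tend to zero in $L^2$. So the mass term is negligible, and the same statement holds for \eqref{KG}.

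\begin{proof}[Proof of Theorem \ref{T3}]
For small $c$ we have $w\sim1$, $|a|\sim1$ and $r_+\le\frac32r_-$. Let $K=x(r+r_+)$ and $\lambda=r_+^4/a^2$. Consider the equatorial geodesic which starts on $\Sigma_0$ at $x=\frac12$ with
\[
\pi(\partial_t)=-1,\qquad \pi(\partial_\varphi)=1/\omega_+,\qquad \pi(D)=-\sqrt{K^2-\lambda\Gamma}.
\]
It has $\pi(W)=-K$ and $\pi(\Phi)^2=\lambda$. So it is null, future directed and ingoing. By Lemma \ref{roots}, $\Delta\le a^2(r-r_+)(r-r_-)/(r_+r_-)$. For $r\ge r_*$ this gives
\[
\frac{\lambda\Gamma}{K^2}\le\frac{r-r_-}{r-r_+}\cdot\frac{r_+}{4r_-}\le\frac34 .
\]
Hence the geodesic reaches $r=r_*$ at a finite time $\tau$. Along the way,
\[
\pi(Z)=\frac{\lambda}{K+\sqrt{K^2-\lambda\Gamma}}-\frac{(1+\xi)K}{\Gamma}.
\]
The last term is bounded, and so are the other components of $\pi$. Thus $-\pi(\mathbf n)\sim1$ on $\Sigma_0$, while $-\pi(\mathbf n)\sim(r_*-r_+)^{-1}\sim(r_*-r_-)^{-1}$ on $\Sigma_\tau$.

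We obtain a solution with $\mathcal E[\psi](0)=1$ whose energy in $\Sigma_\tau\cap\{r\in I\}$ is $\gtrsim(r_*-r_-)^{-1}$. By \eqref{M1}, the term $|\db\psi|^2$ contributes only $O(1)$ to this energy. The claim follows for small $c$.
\end{proof}

\end{document}
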